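\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\QI{{\rm QI}}\def\Comm{{\rm Comm}}
\def\HH{\mathcal H}\def\NN{\mathcal N}\def\II{\mathcal I}\def\BB{\mathcal B}
\def\FF{\mathcal F}\def\XX{\mathcal X}\def\YY{\mathcal Y}

\title{Quasi-isometries of Artin groups of spherical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an irreducible Artin group of spherical type of rank at least $3$ and let $G=A/Z(A)$.
We prove that every quasi-isometry from a finitely generated group to $G$ agrees, on a finite index subgroup and up to bounded error, with a homomorphism with finite kernel and finite index image.
In particular the quasi-isometry group of $G$ is its abstract commensurator.
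This is new in types $D_n$ ($n\ge5$), $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ and $H_4$.
We deduce a description of the groups quasi-isometric to $A$, and we show that two Artin groups of spherical type are quasi-isometric if and only if they are commensurable.
The proofs use the lattice order of $A$ and the top-dimensional cycles of its Salvetti complex, and no surfaces.

\smallskip\noindent
{\bf AMS Subject Classification\ \ } Primary: 20F36. Secondary: 20F65.

\smallskip\noindent
{\bf Keywords\ \ } Artin groups of spherical type, quasi-isometric rigidity, commensurators.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Coxeter matrix} on a finite set $S$ is a symmetric matrix $(m_{s,t})_{s,t\in S}$ with ones on the diagonal and entries in $\{2,3,\dots,\infty\}$ elsewhere.
It is encoded by the \emph{Coxeter graph} $\Gamma$, which has vertex set $S$ and an edge of label $m_{s,t}$ for each pair with $m_{s,t}\ge3$.
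The \emph{Artin group} $A[\Gamma]$ is generated by $S$, with a relation $sts\cdots=tst\cdots$ between the alternating words of length $m_{s,t}$ whenever $s\ne t$ and $m_{s,t}$ is finite.
Adding the relations $s^2=1$ gives the \emph{Coxeter group} $W[\Gamma]$.
We say that $A[\Gamma]$ has \emph{rank} $|S|$, that it is \emph{irreducible} if $\Gamma$ is connected, and that it is of \emph{spherical type} if $W[\Gamma]$ is finite.
The connected graphs of spherical type of rank at least $3$ are the trees $A_n$, $B_n$, $D_n$, $E_6$, $E_7$, $E_8$, $F_4$, $H_3$ and $H_4$.

The rigidity of a group can be examined through its automorphisms, through the isomorphisms between its finite index subgroups, or, most generally, through its quasi-isometries.
For Artin groups of spherical type, automorphisms were determined by Dyer--Grossman \cite{DG} in type $A_n$ and by Charney--Crisp \cite{CC} in type $B_n$.
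Type $D_n$ is due to Soroko \cite{Sor} for $n=4$, to Castel--Paris \cite{CP} for $n\ge6$, and to Paris--Soroko \cite{PS2} for $n=5$.
Commensurability was studied by Cumplido--Paris \cite{CuP} and Soroko \cite{Sor}.
Most of this work passes through mapping class groups, and Paris--Soroko \cite{PS1} ask for methods that do not.

Quasi-isometries are well understood for certain right-angled Artin groups (Bestvina--Kleiner--Sageev \cite{BKS1}, Huang \cite{Hua}) and certain $2$-dimensional ones (Huang--Osajda \cite{HO}, Huang--Osajda--Vaskou \cite{HOV}).
In spherical type the natural object is the quotient $G$ of the Artin group by its center.
In types $A_n$, $B_n$ and $D_4$ this quotient has finite index in a mapping class group \cite{CC,Sor}, so its quasi-isometries are given by the rigidity theorem of Behrstock--Kleiner--Minsky--Mosher \cite{BKMM} and Hamenst\"adt \cite{Ham} (see also Bowditch \cite{Bow}).
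To our knowledge no other spherical type of rank at least $3$ has been treated.
The embedding of $A[D_n]$ used in \cite{CP} has infinite index, and in type $E$ there is no geometric embedding at all (Wajnryb \cite{Waj}).

We prove quasi-isometric rigidity for all irreducible spherical types of rank at least $3$ at once (see Theorem \ref{main}).
It follows that the quasi-isometry group of $G$ is its abstract commensurator (see Corollary \ref{comm}).
We also describe the groups quasi-isometric to the Artin group itself (see Theorem \ref{central}), and we show that quasi-isometry and commensurability coincide among Artin groups of spherical type (see Theorem \ref{class}).
We do not compute the abstract commensurator.

These results come from a local statement: a quasi-isometry which is close to the identity on a large ball is close to the identity everywhere (see Theorem \ref{local}).
Quasi-isometries act on the locally finite top-dimensional cycles of the universal cover of the Salvetti complex.
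Such a cycle is a subset of the group subject to a parity rule, which allows Garside normal forms to be prolonged inside it.
The paths so obtained diverge as in a tree, so a quasiflat has room for only boundedly many of them.
This forces certain quasiflats to contain whole axes of the analogues of Dehn twists, and lets us pass from a ball to infinity.

Several ideas are borrowed.
Supports of top-dimensional cycles, and the extension of geodesics inside them, are used for CAT(0) complexes by Bestvina--Kleiner--Sageev \cite{BKS2}.
The convexity of the Garside metric goes back to Bestvina \cite{Bes} (see also Haettel \cite{Hae}).
Lemma \ref{regions} is a reformulation of results of Paris \cite{Par}, Godelle \cite{God} and Cumplido \cite{Cum}.
The argument of Proposition \ref{expand} is modelled on the rigid expansions of curve complexes of Aramayona--Leininger \cite{AL} and Hern\'andez Hern\'andez \cite{Her}.

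Section \ref{sec2} contains the precise statements.
Section \ref{sec3} deals with the lattice order and Section \ref{sec4} with cycles.
In Section \ref{sec5} we construct the flats that we need, in Section \ref{sec6} we prove the local statement, and in Section \ref{sec7} we derive the other theorems from it.

\section{Definitions and statements}\label{sec2}

We write $\BB(x,R)$ for a ball and $\NN_R(Y)$ for the $R$-neighborhood of a set.
A \emph{$K$-quasi-isometry} is a map $q$ between metric spaces together with a map $q^{-1}$ in the other direction, such that both maps send points at distance $a$ to points at distance at most $Ka+K$, and both compositions move points by at most $K$.
Let $\Lambda$ be a finitely generated group with a word metric.
Its self-quasi-isometries, taken up to bounded distance, form a group $\QI(\Lambda)$.
The isomorphisms between its finite index subgroups, taken up to restriction, form the \emph{abstract commensurator} $\Comm(\Lambda)$.
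There is a natural homomorphism $\Comm(\Lambda)\to\QI(\Lambda)$.
Two groups are \emph{commensurable} if they have isomorphic finite index subgroups.

Unless otherwise stated, $\Gamma$ is connected, of spherical type and of rank $n\ge3$.
We set $A=A[\Gamma]$, $W=W[\Gamma]$ and $G=G[\Gamma]=A/Z(A)$.
We denote by $\Delta$ the Garside element of $A$, and by $\Delta_J$ that of the subgroup $A_J$ generated by $J\subset S$.
The center $Z(A)$ is generated by $\Delta$ or $\Delta^2$.
The map sending $x\in A$ to its class in $G$ and its exponent sum embeds $A$ with finite index in $G\times\Z$.
By Cumplido--Paris \cite[Proposition 6]{CuP}, in any rank,
\begin{equation}\label{icc}
\text{every nontrivial element of }G\text{ has infinitely many conjugates.}
\end{equation}
So $G$ embeds in $\QI(G)$ by left translations.

\begin{thm}\label{main}
Let $\Lambda$ be a finitely generated group and let $f:\Lambda\to G$ be a quasi-isometry.
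Then there exist a finite index subgroup $\Lambda_0$ of $\Lambda$ and a homomorphism $\varphi:\Lambda_0\to G$, with finite kernel and finite index image, which is at bounded distance from the restriction of $f$.
\end{thm}

The theorem fails in rank $2$, where $G$ is virtually free.

\begin{corl}\label{comm}
The natural homomorphism $\Comm(G)\to\QI(G)$ is an isomorphism.
\end{corl}

\begin{proof}
Apply Theorem \ref{main} with $\Lambda=G$.
The kernel of $\varphi$ is trivial by \eqref{icc}, which gives surjectivity.
If an isomorphism $\varphi$ between finite index subgroups is at bounded distance from the identity, then the left translations by $g$ and by $\varphi(g)$ are at bounded distance, hence $\varphi(g)=g$.
\end{proof}

\begin{thm}\label{central}
Let $\Lambda$ be a finitely generated group quasi-isometric to $A$.
Then there is an exact sequence $1\to\Lambda_1\to\Lambda_0\to G_0\to1$, where $\Lambda_0$ has finite index in $\Lambda$, $G_0$ has finite index in $G$, and $\Lambda_1$ is virtually infinite cyclic.
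\end{thm}

\begin{thm}\label{class}
Two Artin groups of spherical type, irreducible or not, are quasi-isometric if and only if they are commensurable.
\end{thm}

The results of \cite{CuP,Sor} decide commensurability except for the comparisons of $D_n$ with $E_n$ and of $F_4$ with $H_4$.
Outside these four pairs, two distinct connected graphs therefore give quasi-isometric Artin groups exactly when both have rank $2$ or when they are $A_n$ and $B_n$.

Most of the paper is devoted to the next theorem.

\begin{thm}\label{local}
For every $K$ there exist $R$ and $D$ with the following property.
Let $q:G\to G$ be a $K$-quasi-isometry.
If $q$ moves each point of $\BB(1,R)$ by at most $K$, or if $q$ is at bounded distance from the identity, then $q$ moves each point of $G$ by at most $D$.
\end{thm}

\section{Straight paths and product regions}\label{sec3}

Let $W$ act as a reflection group on a Euclidean space $V$ of dimension $n$.
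Let $\HH$ be the set of reflecting hyperplanes and $C$ the fundamental chamber, with simple roots $\alpha_s$, walls $H_s$ and edges $\omega_s$.
Since $\Gamma$ is connected, $(\omega_s,\omega_t)>0$ for all $s,t$.
For $J\subset S$ we set $X_J=\bigcap_{s\in J}H_s$, and $w_J$ is the longest element of $W_J$.
A chamber is \emph{adjacent} to a subspace if the latter is an intersection of walls of the chamber.

For $x\in A$ let $C_x$ be the image of $C$ under the class of $x$ in $W$.
Its walls are labeled by $S$, and a word read from $x$ traces a gallery starting at $C_x$.
For $H\in\HH$ let $h_H(x)$ be the number of crossings of $H$, counted with the exponents of the letters, along any word from $1$ to $x$.
If $g$ is \emph{pure}, that is, trivial in $W$, then $h_H(gx)=h_H(g)+h_H(x)$.

We write $x\le y$ if $x^{-1}y$ is a positive word, and $[x,y]$ for the corresponding interval.
A \emph{step} is a pair $(x,y)$ with $x\le y\le x\Delta$.
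It \emph{crosses} the set $\HH(x,y)$ of hyperplanes separating $C_x$ from $C_y$.
Its \emph{first walls} are the walls of $C_x$ in $\HH(x,y)$ and its \emph{last walls} are the walls of $C_y$ in $\HH(x,y)$.
Their labels are the generators which are prefixes, respectively suffixes, of $x^{-1}y$.
The following facts are classical (see \cite{Bou,BS,Del,Cha}).
\begin{itemize}
\item[(P1)]
$(A,\le)$ is a lattice with finite intervals.
Left multiplications and right multiplication by $\Delta$ preserve the order.
\item[(P2)]
The map $y\mapsto C_y$ is a bijection from $[x,x\Delta]$ to the set of chambers, and $C_{x\Delta}=-C_x$.
In this interval, $y\le y'$ if and only if $\HH(x,y)\subset\HH(x,y')$.
\item[(P3)]
Let $x_0,\dots,x_k$ be a sequence of steps.
If the first walls of each step are last walls of the preceding one, then $x_j=x_k\wedge x_0\Delta^j$.
If the last walls of each step are first walls of the next one, then $x_j=x_0\vee x_k\Delta^{j-k}$.
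\item[(P4)]
The hyperplanes crossed by a positive word read from $x$ have the same intersection as the walls of $C_x$ labeled by its letters.
If $C_x$ is adjacent to $X$ and no first wall of a step $(x,y)$ contains $X$, then no element of $\HH(x,y)$ contains $X$.
\end{itemize}

Set $\delta(x,y)=\min\{k\in\Z\mid y\le x\Delta^k\}$ and $d(x,y)=\max(\delta(x,y),\delta(y,x))$.
Then $d$ is the word metric for the generating set $[\Delta^{-1},\Delta]$, and we give $G$ the quotient metric.
A set $Y\subset A$ is \emph{saturated} if $Y\Delta=Y$.
We identify such a set with its image in $G$.
Any two points of a saturated sublattice are joined inside it by the steps of a normal form.
We will often use the standard fact that, for subgroups $\Lambda_1,\dots,\Lambda_k$ of a finitely generated group,
\begin{equation}\label{coarse}
\text{for every }R\text{ there is }R'\text{ such that }\textstyle\bigcap_i\NN_R(\Lambda_i)\subset\NN_{R'}(\bigcap_i\Lambda_i).
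\end{equation}

A path $(x_i)$ is \emph{straight} if each $(x_i,x_{i+1})$ is a step with $x_{i+1}\ne x_i,x_i\Delta$ whose last walls are exactly the first walls of the next step.
By (P3),
\begin{equation}\label{straight}
x_j=x_k\wedge x_i\Delta^{j-i}=x_i\vee x_k\Delta^{j-k}\quad\text{for }i\le j\le k.
\end{equation}
For a nonempty saturated sublattice $Y$, let $\rho_Y(x)$ be the least $c$ such that $p\le x\le p\Delta^c$ for some $p\in Y$.
It lies between $d(x,Y)$ and $2d(x,Y)$.

\begin{lem}\label{convex}
If $(x_j)$ and $(y_j)$ are straight paths, then $\delta(x_j,y_j)$ and $\rho_Y(x_j)$ are convex functions of $j$.
\end{lem}

\begin{proof}
The number $\delta(a\wedge a',b\vee b')$ is the largest of $\delta(a,b)$, $\delta(a,b')$, $\delta(a',b)$ and $\delta(a',b')$.
Write $x_j$ as a meet and $y_j$ as a join using \eqref{straight}.
Then $\delta(x_j,y_j)$ is a maximum of four affine functions of $j$ on $[i,k]$.

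Let $p^-(x)$ be the largest element of $Y$ below $x$ and $p^+(x)$ the smallest one above $x$.
Then $\rho_Y(x)=\delta(p^-(x),p^+(x))$.
The map $p^-$ preserves meets, $p^+$ preserves joins, and both commute with $\Delta$, so the same argument applies.
\end{proof}

Two straight rays are \emph{asymptotic} if $d(x_i,y_i)$ is bounded.
In that case $\delta(x_i,y_i)$ is non-increasing, by Lemma \ref{convex}.
Otherwise $d(x_i,y_i)\ge i-c$ for some constant $c$.

For $J\subset S$ we define the \emph{twist} $z_J=\Delta_J^2$ and the \emph{product region}
\[
P_J=\{x\in A\mid x\le z_Jx\}.
\]
If $C_x$ is adjacent to $X_J$, then $J(x)$ denotes the set of labels of its walls containing $X_J$.

\begin{lem}\label{regions}
Let $J\subset S$.
\begin{itemize}
\item[(1)]
$P_J$ is a saturated sublattice, equal to $\{x\mid x\le z_J^kx\}$ for every $k\ge1$.
\item[(2)]
If $x\in P_J$, then $C_x$ is adjacent to $X_J$ and $z_Jx=xz_{J(x)}$.
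\item[(3)]
If one end of a step lies in $P_J$ and the chamber of the other is adjacent to $X_J$, then both ends lie in $P_J$.
\item[(4)]
$P_J$ contains the centralizer $Z_A(z_J)$ and is a finite union of right cosets of it.
\end{itemize}
\end{lem}

\begin{proof}
Let $(x,y)$ be a step whose two chambers are adjacent to $X_J$.
Write $x^{-1}y=u_1u_2$, where $1\le u_1\le\Delta_{J(x)}$ and $u_2$ is positive with no prefix in $J(x)$.
Then $u_2$ sends the positive roots of $W_{J(y)}$ to those of $W_{J(x)}$, hence simple roots to simple roots.
The resulting equalities $tu_2=u_2t'$ are reduced, so they hold in $A$.
Therefore
\begin{equation}\label{ribbon}
xz_{J(x)}x^{-1}=yz_{J(y)}y^{-1}.
\end{equation}

The set $P^k=\{x\mid x\le z_J^kx\}$ is a saturated sublattice containing $1$.
If $x\in P^k$, then a positive word from $x$ to $z_J^kx$ crosses $H$ exactly $h_H(z_J^k)$ times.
This number is nonzero exactly when $H\supset X_J$, so $C_x$ is adjacent to $X_J$ by (P4).
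Joining $1$ to $x$ in $P^k$ and using \eqref{ribbon}, we get $z_Jx=xz_{J(x)}$.
Thus $P^k\subset P^1\subset P^k$, which proves (1) and (2).
Part (3) follows from \eqref{ribbon}.
Finally $Z_A(z_J)$ preserves $P_J$, and by (2) two points of $P_J$ with the same chamber differ by an element of $Z_A(z_J)$.
\end{proof}

The \emph{twist line} through $x\in P_J$ is $L(x)=\{x\Delta_{J(x)}^i\Delta^j\mid i,j\in\Z\}\subset P_J$, and we set $L_J=L(1)$.
It lies within distance $1$ of $\langle z_J\rangle x\langle\Delta\rangle$.
So two twist lines of $P_J$ that pass within distance $R$ of each other are at Hausdorff distance at most $R+2$.
If $J\ne\emptyset,S$, then the path $(x\Delta_{J(x)}^i)$ is straight.
By \eqref{straight} the map $x\Delta_{J(x)}^i\Delta^j\mapsto(i+j,j)$ is then a lattice isomorphism from $L(x)$ to $\Z^2$, and $L(x)$ is a quasi-geodesic of $G$.

\begin{lem}\label{inter}
Let $J\subset S$ be connected.
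We have $\bigcap_{I\in\II}P_I\subset L_J$ in each of the following cases.
\begin{itemize}
\item[(a)]
$\II$ consists of the sets $\{t\}$ for $t\in J$ and $S\setminus\{p\}$ for $p\notin J$.
\item[(b)]
$|J|=n-1$ and $\II$ consists of the sets $\{t\}$ for $t\in J$.
\item[(c)]
$\Gamma$ is a path $s,t,r$, and either $J=\{t\}$ and $\II=\{\{s,t\},\{t,r\}\}$, or $J=\{s\}$ and $\II=\{\{s,t\},\{r\}\}$.
\end{itemize}
\end{lem}

\begin{proof}
The intersection is connected by steps and contains $1$.
A step between two of the chambers $\pm C,\pm w_JC$ which has one end in $L_J$ has both ends in $L_J$.
So it suffices to show that a chamber $C'$ adjacent to all the $X_I$ is one of these four.

In Case (a) each $H_t$, $t\in J$, is a wall of $C'$.
Distinct simple roots of $C'$ have non-positive product and $J$ is connected, so the $\alpha_t$ all have the same sign on $C'$.
For $p\notin J$ one of $\pm\omega_p$ is an edge of $C'$.
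Edges of a chamber make acute angles, so this sign does not depend on $p$.
The two signs determine $C'$.

Case (b) and the first part of (c) reduce to (a), since $C'$ is then also adjacent to $X_J$.
In the second part of (c) we may assume that $\omega_r$ is an edge of $C'$, so $C'=wC$ with $w\in W_{\{s,t\}}$.
Since $H_r$ is a wall of $C'$, $w$ fixes $\alpha_r$.
So $w$ fixes the projection of $\alpha_r$ to the plane of $\alpha_s$ and $\alpha_t$, which is nonzero and orthogonal to $\alpha_s$.
Hence $w\in\{1,s\}$.
\end{proof}

\begin{lem}\label{displ}
Let $J\ne\emptyset,S$, $z=z_J$ and $\rho=\rho_{P_J}$.
For $y\in A$ and $k\ge1$ set
\[
\mu_k(y)=\max\big(0,\ \delta(y,z^ky)-2k,\ \delta(z^ky,y)\big).
\]
Then $\mu_k(y)\le\rho(y)$, with equality when $k$ is large enough.
\end{lem}

\begin{proof}
Let $c=\rho(y)$ and take $p\in P_J$ with $p\le y\le p\Delta^c$.
The inequality follows from $p\le z^kp\le p\Delta^{2k}$.

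For $0\le j\le k$ set $y_j=y\Delta^{2j}\wedge z^ky$.
Since $p\Delta^{2j}\wedge z^kp=z^jp$, the element $z^{-j}y_j$ lies in the finite set $[p,p\Delta^c]$.
If $k$ is large, there are therefore $j<j'$ with $y_{j'}=z^{j'-j}y_j$.
As $y_j\le y_{j'}$, the point $x=y_j$ lies in $P_J$ by Lemma \ref{regions}\,(1).

Let $\mu=\mu_k(y)$.
Both $y\Delta^{-\mu}$ and $z^ky\Delta^{2j-2k-\mu}$ are below $x$, and both $y\Delta^{2j}$ and $z^ky$ are above $x$.
Computing in $L(x)\simeq\Z^2$, we get
\[
z^{-j}x=x\Delta^{-2j}\vee z^{-k}x\ \le\ y\ \le\ x\Delta^\mu\wedge z^{-k}x\Delta^{2k-2j+\mu}=z^{-j}x\Delta^\mu.
\]
Thus $\rho(y)\le\mu$.
\end{proof}

\section{Top-dimensional cycles}\label{sec4}

By Deligne \cite{Del} and Salvetti \cite{Sal}, $A$ acts freely and cocompactly on a contractible regular CW complex $\Sigma$ of dimension $n$.
Its cells correspond to the intervals $[g,g\Delta_I]$, ordered by inclusion, so its $n$-cells are indexed by $A$.
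We call $Q\subset A$ a \emph{cycle} if the sum of the corresponding $n$-cells is a locally finite cycle modulo $2$.
Cycles are added by symmetric difference.
The $n$-cells containing $[h,h\Delta_I]$ are indexed by $[h\Delta_I\Delta^{-1},h]$.
So $Q$ is a cycle if and only if
\begin{equation}\label{even}
\big|\,Q\cap[g,\,g\Delta_{S\setminus\{s\}}^{-1}\Delta]\,\big|\text{ is even for all }g\in A,\ s\in S.
\end{equation}

\begin{lem}\label{parity}
Let $Q$ be a cycle, let $x\in A$, and let $T$ be a set of walls of $C_x$.
The number of steps $(x,y)$ with $y\in Q$ whose set of first walls is $T$ is odd if and only if $x\in Q$.
\end{lem}

\begin{proof}
For $I\subset S$ let $N(I)$ be the number of steps $(x,y)$ with $y\in Q$ whose first walls have their labels in $I$.
Suppose $s\in I$.
Each $u\in[1,\Delta]$ is uniquely a product $u_1u_2$ with $u_1\in[1,\Delta_{S\setminus\{s\}}]$ and $u_2\in[1,\Delta_{S\setminus\{s\}}^{-1}\Delta]$.
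A generator other than $s$ is a prefix of $u$ if and only if it is a prefix of $u_1$.
So $N(I)$ is a sum of numbers of the form \eqref{even}, and it is even.
Since $N(\emptyset)$ is $1$ if $x\in Q$ and $0$ otherwise, we conclude by inclusion--exclusion.
\end{proof}

Taking all walls for $T$, we see that cycles are saturated.
We also see that \emph{a straight path which ends in a cycle can be prolonged indefinitely inside this cycle}.

\begin{lem}\label{push}
For every $K$ there is $D$ such that each $K$-quasi-isometry $q$ of $G$ induces an additive bijection $q_*$ of the set of cycles, with inverse $(q^{-1})_*$, satisfying the following.
\begin{itemize}
\item[(1)]
The Hausdorff distance between $q_*Q$ and $q(Q)$ is at most $D$.
\item[(2)]
If $q$ moves each point of $\BB(1,R)$ by at most $K$, then $q_*Q$ and $Q$ agree on $\BB(1,R-D)$.
\end{itemize}
\end{lem}

\begin{proof}
The map $q\times{\rm id}$ of $G\times\Z$ gives a quasi-isometry $\tilde q$ of $A$.
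Since $\Sigma$ is uniformly contractible, we can construct, skeleton by skeleton, a chain map that sends each cell to a chain uniformly close to the image of its vertices under $\tilde q$.
It defines $q_*$, and $q_*Q\subset\NN_D(q(Q))$.

Suppose such a chain map $f$ comes from a quasi-isometry which is close to the identity on some region.
The same construction gives a homotopy $\eta$ of bounded displacement with $f+{\rm id}=\partial\eta+\eta\partial$ on the cells deep inside this region.
There are no cells of dimension $n+1$, so $f+{\rm id}=\eta\partial$ on $n$-cells.
This gives (2).
It also gives $(q^{-1})_*q_*=q_*(q^{-1})_*={\rm id}$, and hence the other half of (1).
\end{proof}

A cycle $Q$ is \emph{$N$-thin} if, for all $1\le a\le b$, every subset of $Q$ whose mutual distances in $A$ lie between $a$ and $b$ has at most $N(b/a)^n$ elements.
It is \emph{thin} if this holds for some $N$.
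Left translates and pointwise limits of $N$-thin cycles are $N$-thin cycles.
If $Q$ is $N$-thin, then $q_*Q$ is $N'$-thin with $N'$ depending only on $N$ and $K$, because it lies in a uniform neighborhood of $\tilde q(Q)$.

\begin{lem}\label{few}
An $N$-thin cycle contains at most $6^nN$ pairwise non-asymptotic straight rays.
\end{lem}

\begin{proof}
Given finitely many such rays, their $i$-th points have mutual distances between $i/2$ and $3i$ for $i$ large.
\end{proof}

\begin{lem}\label{germ}
Let $J\ne\emptyset,S$, let $Q$ be a cycle, and let $x\notin P_J$.
\begin{itemize}
\item[(1)]
If $x\in Q$, then $Q$ contains a straight ray $(x_i)$ with $x_0=x$ and $\rho_{P_J}(x_i)\ge\rho_{P_J}(x)+i$.
\item[(2)]
If $Q$ is thin, then $z_J^kx\in Q$ for only finitely many $k\in\Z$.
\end{itemize}
\end{lem}

\begin{proof}
Write $z=z_J$ and $\rho=\rho_{P_J}$.
Let $c=\rho(x)\ge1$, take $p\in P_J$ with $p\le x\le p\Delta^c$, and set $x_{-1}=x\wedge p\Delta^{c-1}$.
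Then $(x_{-1},x)$ is a step and $\rho(x_{-1})<c$, so $x\ne x_{-1},x_{-1}\Delta$.
Prolong this step to a straight ray inside $Q$.
Part (1) follows from the convexity of $\rho$.

Suppose $z^kx\in Q$ for infinitely many $k$, and apply (1) to each of these points.
By Lemma \ref{few} there is an infinite set of $k$ for which the rays are asymptotic and have second point $z^ky$, with $y$ independent of $k$.
We have $\rho(y)>\rho(x)$.
Since $\delta$ is non-increasing along asymptotic rays, for $k<k'$ in this set we get
\[
\mu_{k'-k}(y)\le\mu_{k'-k}(x)\le\rho(x)<\rho(y).
\]
This contradicts Lemma \ref{displ} when $k'-k$ is large.
\end{proof}

\section{Flats and twist lines}\label{sec5}

We call $J$ \emph{special} if there is a leaf $s$ of $\Gamma$ such that $J=\{s\}$ (\emph{first kind}) or $J=S\setminus\{s\}$ (\emph{second kind}).
We fix such $J$ and $s$ throughout this section.
Let $x\in P_J$.
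In the first kind exactly one wall of $C_x$ contains $X_J$, and in the second kind exactly one does not.
We call this wall \emph{distinguished}.
Set $x^+=x\Delta_{J(x)}$ in the first kind and $x^+=x\Delta_{J(x)}^{-1}\Delta$ in the second kind.

\begin{lem}\label{plus}
Let $x\in P_J$.
Then $(x,x^+)$ is the only step from $x$ to a point of $P_J$ whose only first wall is the distinguished one.
A cycle contained in a bounded neighborhood of $P_J$ is a union of twist lines of $P_J$.
\end{lem}

\begin{proof}
Let $(x,y)$ be such a step.
In the first kind let $J(x)=\{t\}$.
As in the proof of Lemma \ref{regions}, $x^{-1}y=tu_2=u_2t'$.
A generator which is a prefix of $u_2$ would be a prefix of $x^{-1}y$ other than $t$, so $u_2=1$.
In the second kind the step crosses no hyperplane containing the line $X_J$, by (P4).
Both $C_x$ and $C_y$ have an edge on this line, and these edges are opposite since $y\ne x$.
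So the step crosses all the other hyperplanes, and $y=x^+$.

A cycle $Q$ in a bounded neighborhood of $P_J$ lies in $P_J$ by Lemma \ref{germ}\,(1).
By Lemma \ref{parity} we then have $x\in Q$ if and only if $x^+\in Q$.
\end{proof}

We now construct a flat in $P_J$.
For a braid group it would be spanned by Dehn twists and by the axis of a pseudo-Anosov class supported next to the curve defined by $J$.

Partition $S$ into blocks $S_1,\dots,S_{n-1}$, all singletons except for one pair of adjacent vertices, as follows.
In the first kind $S_1=\{s\}$ and $S_2=\{t,r\}$, where $t$ is the neighbor of $s$ and $r$ is another neighbor of $t$.
In the second kind $S_{n-1}=\{s\}$ and $S_{n-2}$ is any pair of adjacent vertices of $J$.
Set $V_0=V$ and $V_i=X_{S_1\cup\dots\cup S_i}$.
A hyperplane has \emph{level} $i$ if it contains $V_i$ but not $V_{i-1}$.
The hyperplanes of level $i$ cut $V_{i-1}/V_i$ into \emph{pieces}.
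These are two half-lines or, at the level of the pair, $2m$ sectors bounded by $m\ge3$ lines.

A choice of one piece at each level determines a chamber.
Indeed, take $\xi_i\in V_{i-1}$ projecting into the $i$-th piece, and take the chamber containing $\xi_{n-1}+\epsilon\xi_{n-2}+\epsilon^2\xi_{n-3}+\cdots$ for small $\epsilon>0$.
This chamber is adjacent to every $V_i$.
It lies on the same side as the $i$-th piece of each hyperplane of level $i$, and its walls of level $i$ correspond to the sides of that piece.
The chamber $C$ arises in this way, from pieces which we call the \emph{base} pieces.

Give the color $1$ to the block $\{s\}$, the colors $2$ and $3$ to the pair, and the colors $4,\dots,n$ to the other blocks.
Number the sectors cyclically as $\sigma_k$, $k\in\Z/2m\Z$, with $\sigma_0$ the base one.
Let $\kappa:\Z\to\Z$ be the $6$-periodic sequence with
\[
(\kappa(0),\dots,\kappa(5))=(0,1,-1,0,-1,1).
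\]
Its successive differences are $1,-2,1,-1,2,-1$, so they alternate in sign.
For $\nu\in\Z^n$ let $C(\nu)$ be the chamber given by the sector $\sigma_{\kappa(\nu_2-\nu_3)+m\nu_3}$ and, at the level of each color $i\ne2,3$, by the base piece multiplied by $(-1)^{\nu_i}$.

Let $j=\nu_2-\nu_3$.
One turns from $\kappa(j)$ towards $\kappa(j+1)$ and towards $\kappa(j-1)$ through the same side of the sector.
Give the color $2$ to the corresponding wall of $C(\nu)$, the color $3$ to the other wall of that level, and to each remaining wall the color of its level.
Write $e_I=\sum_{i\in I}e_i$ and $\mathbf 1=(1,\dots,1)$.
The wall of color $i$ separates $C(\nu)$ from $C(\nu\pm e_I)$ if and only if $i\in I$.
Moreover, the set of hyperplanes separating $C(\nu)$ from $C(\nu+e_I)$ increases with $I$.
By (P2) there is thus a unique map $\phi:\Z^n\to A$ such that $\phi(0)=1$, $C_{\phi(\nu)}=C(\nu)$, and each $(\phi(\nu),\phi(\nu+e_I))$ is a step.
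The first and the last walls of this step are those with colors in $I$.
We have $\phi(\nu+\mathbf 1)=\phi(\nu)\Delta$ and $\phi(\nu+e_1)=\phi(\nu)^+$, and $F=\phi(\Z^n)$ lies in $P_J$ by Lemma \ref{regions}\,(3).

\begin{lem}\label{flat}
\begin{itemize}
\item[(1)]
The map $\phi$ is an injective lattice homomorphism and $F$ is a thin cycle.
\item[(2)]
There is a finite set $U\subset Z_A(z_J)$ such that, for every $R$, the set $\bigcap_{u\in U}\NN_R(uF)$ lies in a bounded neighborhood of $L_J$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\nu\ge0$ as $e_{I_1}+\dots+e_{I_k}$ with $I_1\supset\dots\supset I_k$.
By (P3) the corresponding steps form a normal form, from any starting point $\nu_0$.
So $\phi(\nu_0+\nu)\wedge\phi(\nu_0)\Delta=\phi(\nu_0+e_{I_1})$.
If $\nu,\nu'\ge0$ have disjoint supports, it follows that $\phi(\nu_0+\nu)\wedge\phi(\nu_0+\nu')=\phi(\nu_0)$.
Thus $\phi$ preserves meets, and dually joins.
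It is injective because $\phi(\nu+e_i)\ne\phi(\nu)$.
Hence it is an isometric embedding for the sup metric of $\Z^n$, and the counting condition for thinness holds.

We check \eqref{even}.
Let $\omega$ be the edge of $C_g$ opposite to the wall labeled by the given generator.
The interval in \eqref{even} consists of the $y\in[g,g\Delta]$ such that no element of $\HH(g,y)$ contains $\omega$.
If it meets $F$, then it does so in a cube $\phi([\nu,\nu+e_I])$.
So it suffices, given a point $y=\phi(\nu)$ of the interval, to find another one in $F$.
Give each hyperplane the sign $+$, $0$ or $-$ according as $\omega$ lies on the side of $C_y$, on the hyperplane, or on the other side.
A step from $y$ crossing only positive hyperplanes ends in the interval, and a step to $y$ crossing only negative hyperplanes starts in the interval.

Consider the level $i$ for which $\omega\in V_{i-1}\setminus V_i$.
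If it has a single color $k$, then all its hyperplanes have the same nonzero sign, and one of $\phi(\nu\pm e_k)$ will do.
Otherwise number its lines $1,\dots,m$, starting from the wall of color $2$.
Their signs form a monotone sequence with at most one zero.
For some $1\le k,l<m$ the moves $e_2$, $-e_3$, $-e_2$, $e_3$ cross the lines numbered in $[1,k]$, $[k+1,m]$, $[1,l]$, $[l+1,m]$, respectively.
If the signs are non-increasing, then $e_2$ or $-e_3$ will do.
If they are non-decreasing, then $-e_2$ or $e_3$ will do.
This proves (1).

Let $\Pi=\{\pi\in(2\Z)^n\mid\pi_2\equiv\pi_3\bmod 6\}$.
For $\pi\in\Pi$ we have $C(\nu+\pi)=C(\nu)$, hence $\phi(\nu+\pi)=\phi(\pi)\phi(\nu)$.
So $B=\phi(\Pi)$ is a group of pure elements, at finite Hausdorff distance from $F$.
At the level of a color $i\ne2,3$ we have $h_H(\phi(\pi))=\pi_i$.
At the level of the pair this number is $\pi_3+\frac23(\pi_2-\pi_3)$ for the two lines bounding $\sigma_0$, and $\pi_3$ for the other lines.
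Thus an element of $B$ is determined by the numbers $h_H$.
These are invariant under conjugation by a pure element $u$, so $B\cap uBu^{-1}$ commutes with $u$.
Let $U$ consist of $1$ and the $z_I$ with $I\in\II$, where $\II$ is as in Lemma \ref{inter}\,(a).
Then $\bigcap_{u\in U}uBu^{-1}\subset\bigcap_{I\in\II}P_I\subset L_J$, and (2) follows from \eqref{coarse}.
\end{proof}

From now on we merge the colors $3,\dots,n$ into the color $3$, and we set
\[
\psi(a,b,c)=\phi\big(ae_1+be_2+c(e_3+\dots+e_n)\big).
\]
This is a lattice embedding of $\Z^3$.
A \emph{$k$-step} is the image of a unit move in the $k$-th coordinate.

\begin{lem}\label{six}
Let $k\in\{2,3\}$.
Among any six consecutive $k$-steps there is one with the following property.
In the first kind, it starts at a chamber all of whose walls, apart from $H_s$ and those orthogonal to $H_s$, have color $k$.
In the second kind, the hyperplanes that it crosses have intersection $X_J$.
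\end{lem}

\begin{proof}
In the first kind, the chamber of $\psi(a,b,c)$ is $\pm C$ or $\pm sC$ when $b-c$ is congruent to $0$ or $3$ modulo $6$.
The only wall to be considered is then $H_t$ or $sH_t$.
It has color $2$ for one of these residues and color $3$ for the other.

In the second kind, the steps cross only hyperplanes containing $X_J$.
One of the six moves in direction $e_k$ of $\Z^n$ crosses at least two of the $m$ lines, and it suffices to treat this move.
Let $x$ be its starting point and let $J'=J\setminus S_{n-2}$.
By (P4) the roots of the hyperplanes crossed have the same span $E$ as the simple roots of $C_x$ with labels in some $I\subset J(x)$.
Since two lines are crossed, $I\cup J'(x)=J(x)$.
The group $W_{J'}$ fixes $X_{J'}$ pointwise, so it preserves the set of hyperplanes crossed, and hence $E$.
Therefore each simple root labeled by $J'(x)\setminus I$ is orthogonal to $E$.
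As $J(x)$ is connected, $I=J(x)$.
\end{proof}

Set $E_M=\{\psi(0,b,0)\mid0\le b\le M\}$.
The next proposition is the key to the paper.

\begin{prop}\label{noexit}
For every $N$ there is $M$ such that each $N$-thin cycle containing $E_M$ contains the twist line through some point of $E_M$.
\end{prop}

\begin{proof}
Suppose a cycle $Q$ contains $\psi(0,b,0)$ but not the twist line through it.
Then for some $\theta$ exactly one of $x=\psi(\theta,b,0)$ and $x^+$ lies in $Q$.
By Lemma \ref{parity} there is a step $(x,y)$ with $y\in Q$ and $y\ne x^+$ whose only first wall is the distinguished one, and $y\notin P_J$ by Lemma \ref{plus}.
Prolonging it, we obtain a bi-infinite straight path $(\ell_i)$ such that
\[
\ell_i=\psi(i,b,0)\text{ for }i\le\theta,\qquad\ell_{\theta+1}\notin P_J,\qquad\ell_i\in Q\text{ for }i>\theta.
\]
By Lemma \ref{few} it is enough to prove the following.
If two such paths $\ell$ and $\ell'$, associated with $(b,\theta)$ and $(b+M,\theta')$ where $M\ge2$, are asymptotic as $i\to+\infty$, then $M$ is bounded in terms of $\Gamma$.

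The distance between $\ell_i$ and $\ell'_i$ is bounded on $\Z$.
A bounded convex function on $\Z$ is constant, so by Lemma \ref{convex} the inequalities
\begin{equation}\label{parallel}
\ell_i\le\ell'_i\le\ell_{i-M}\Delta^M,
\end{equation}
which hold for very negative $i$, hold for all $i$.
Replacing the pair $(\ell,\ell')$ by $(\ell',(\ell_{i-M}\Delta^M)_i)$ preserves \eqref{parallel}, exchanges the roles of the colors $2$ and $3$, and replaces $\theta'-\theta$ by $M-(\theta'-\theta)$.
Lemma \ref{six} is symmetric in these colors and invariant under translations of $\Z^3$.
So we may assume $\theta'-\theta\le M/2$, $b=0$ and $\theta'=0$.

For $M/2+1\le j\le M$ we have $1-j\le\theta$, and we set
\[
x_j=\psi(0,j,0),\qquad y_j=\ell'_1\wedge\ell_{1-j}\Delta^j=\ell'_1\wedge\psi(1,j,j).
\]

\emph{Claim.}
We have $x_j\le y_j\le\psi(1,j,1)$ and $y_j\notin P_J$.
The only first wall of the step $(x_j,y_j)$ is the distinguished one.

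\emph{Proof of the claim.}
The inequalities follow from $x_M\le\ell'_1\le x_M\Delta=\psi(1,M+1,1)$.
We have $\ell_1\le y_j$ by \eqref{parallel}.
By \eqref{straight} and \eqref{parallel},
\[
\ell'_1=\ell'_0\vee\ell'_{1+M}\Delta^{-M}\le x_M\vee\ell_1\le x_M\vee y_j\le\ell'_1.
\]
Since $P_J$ is a sublattice containing $x_M$ but not $\ell'_1$, it does not contain $y_j$.
Finally, \eqref{straight} gives $\ell'_1\wedge\psi(0,M+1,1)=x_M$.
So $y_j\wedge\psi(0,j+1,1)\le x_M\wedge\psi(1,j,j)=x_j$, and no first wall has color $2$ or $3$.
The claim is proved.

\emph{Case 1: $J$ is of the first kind.}
Let $J(x_j)=\{t_1\}$.
Since $y_j\ne x_j^+$, the element $x_j^{-1}y_j$ has a prefix $t_1t_2$ with $t_2\in S\setminus\{t_1\}$.
As $t_2$ is not a prefix of it, $t_2$ does not commute with $t_1$.
Now $x_jt_1=\psi(1,j,0)$ and $x_jt_1t_2\le\psi(1,j,1)$.
So the wall labeled $t_2$ at $\psi(1,j,0)$ has color $3$, and it is not orthogonal to $H_s$.
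By Lemma \ref{six} this cannot happen for six consecutive values of $j$.

\emph{Case 2: $J$ is of the second kind.}
For $j<M$ the points $x_{j+1}$ and $y_j$ both lie between $x_j$ and $y_{j+1}$, and $y_{j+1}\le x_j\Delta$.
Hence
\[
\HH(x_j,x_{j+1})\sqcup\HH(x_{j+1},y_{j+1})=\HH(x_j,y_j)\sqcup\HH(y_j,y_{j+1}).
\]
All elements of $\HH(x_j,x_{j+1})$ contain $X_J$, and by (P4) no element of $\HH(x_j,y_j)$ does.
So $\HH(x_j,y_j)\subset\HH(x_{j+1},y_{j+1})$, and in case of equality $\HH(y_j,y_{j+1})=\HH(x_j,x_{j+1})$.
If moreover these hyperplanes have intersection $X_J$, then $C_{y_j}$ is adjacent to $X_J$ by (P4), and $y_j\in P_J$ by Lemma \ref{regions}\,(3), contrary to the claim.
By Lemma \ref{six} the inclusion is therefore strict for at least one of any six consecutive values of $j$.
Since $\HH$ is finite, $M$ is bounded.
\end{proof}

\section{Quasi-isometries close to the identity}\label{sec6}

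Let $q$ be a quasi-isometry of $G$ and let $z\in A$ be a conjugate of a generator or of a twist $z_J$ with $J\ne\emptyset,S$.
We say that $q$ \emph{fixes} $z$ if $q(\langle z\rangle)$ is at finite Hausdorff distance from $\langle z\rangle$ in $G$.
Since $\langle z\rangle$ is a quasi-geodesic, it suffices that $q$ or $q^{-1}$ send it into a bounded neighborhood of itself.
We write ${}^gx=gxg^{-1}$.
Then $q$ fixes ${}^gz$ if and only if the map $x\mapsto g^{-1}q(gx)$ fixes $z$, and this map has the same constants as $q$.
Every generator is conjugate to a leaf, so its square is conjugate to a special twist of the first kind.

\begin{lem}\label{start}
Let $\sigma$ be a conjugate of a generator.
For every $K$ there is $R$ such that each $K$-quasi-isometry moving the points of $\BB(1,R)$ by at most $K$ fixes $\sigma$.
\end{lem}

\begin{proof}
Write $\sigma={}^gs$ with $s$ a leaf, and take $F$ and $U$ for $J=\{s\}$.
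The cycles $q_*(guF)$, $u\in U$, are $N$-thin with $N$ depending only on $K$.
Let $M$ be given by Proposition \ref{noexit}.
If $R$ is large, then $q_*(guF)$ contains $guE_M$ by Lemma \ref{push}\,(2).
So it contains the translate by $g$ of a twist line of $P_J$, which is at finite Hausdorff distance from $\langle\sigma\rangle$.
Thus $q^{-1}(\langle\sigma\rangle)$ lies in a bounded neighborhood of each $guF$, hence of $gL_J$ by Lemma \ref{flat}\,(2).
\end{proof}

\begin{prop}\label{preserve}
Let $J$ be special.
For every $K$ there is $D$ such that, if a $K$-quasi-isometry $q$ fixes $z_J$, then the following hold.
\begin{itemize}
\item[(1)]
The Hausdorff distance between $q(P_J)$ and $P_J$ is at most $D$.
\item[(2)]
Both $q$ and $q^{-1}$ send each twist line of $P_J$ into the $D$-neighborhood of a twist line of $P_J$.
\end{itemize}
\end{prop}

\begin{proof}
Write $z=z_J$, and call a constant \emph{uniform} if it depends only on $K$ and $\Gamma$.
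Let $g\in Z_A(z)$.
The cycle $Q=(q^{-1})_*(gF)$ is $N$-thin with $N$ uniform.
Let $N'$ be a uniform constant such that $q_*$ sends $N$-thin cycles to $N'$-thin ones, and let $M$ be given by Proposition \ref{noexit} for $N'$.

The sets $z^kgE_M$, $k\ge0$, lie in $gF$ and go to infinity in $G$ at bounded distance from $\langle z\rangle$.
Since $q$ fixes $z$, there are $R$ and integers $k'$ with $|k'|\to\infty$ such that $q^{-1}(z^kgE_M)\subset\BB(z^{k'},R)$.
Along a subsequence $z^{-k'}Q$ converges pointwise to an $N$-thin cycle $Q_\infty$, and $Q_\infty\subset P_J$ by Lemma \ref{germ}\,(2).
For large $k$ in the subsequence, the cycle $Q'=z^{k'}Q_\infty\subset P_J$ agrees with $Q$ on as large a ball about $z^{k'}$ as we wish.
By Lemma \ref{push}\,(1) applied to $Q+Q'$, the cycle $q_*Q'$ then agrees with $q_*Q=gF$ on $z^kgE_M$.

So $q_*Q'$ contains $z^kgE_M$, and hence the twist line through one of its points.
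This line is invariant under $z$, so it meets $gE_M$.
Thus $g$ is uniformly close to $q_*Q'$, and therefore to $q(P_J)$.
By Lemma \ref{regions}\,(4), $P_J$ lies in a uniform neighborhood of $q(P_J)$.
The same holds for $q^{-1}$, which proves (1).

Let $L$ be a twist line of $P_J$.
By (1) it passes uniformly close to $q(g)$ for some $g\in Z_A(z)$.
For $u\in U$ the cycle $q_*(guF)$ lies in a bounded neighborhood of $P_J$, so it is a union of twist lines by Lemma \ref{plus}.
It passes uniformly close to $q(g)$, hence $L$ lies in a uniform neighborhood of it.
So $q^{-1}(L)$ lies in a uniform neighborhood of each $guF$, and thus of $gL_J=L(g)$.
Exchanging $q$ and $q^{-1}$ completes the proof.
\end{proof}

\begin{corl}\label{rules}
Let $q$ be a $K$-quasi-isometry of $G$.
\begin{itemize}
\item[(1)]
Let $J$ and $\II$ be as in Case (b) or (c) of Lemma \ref{inter}, and let $g\in A$.
If $q$ fixes ${}^gz_I$ for all $I\in\II$, then $q$ fixes ${}^gz_J$.
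\item[(2)]
If $q$ fixes every conjugate of every generator, then $q$ moves points by at most a constant depending only on $K$ and $\Gamma$.
\end{itemize}
\end{corl}

\begin{proof}
In (1) each $z_I$ is conjugate to a special twist, and $L_J\subset P_I$.
By Proposition \ref{preserve}, $q(gL_J)$ lies in a bounded neighborhood of each $gP_I$.
So it lies in a bounded neighborhood of $gL_J$, by Lemma \ref{regions}\,(4), \eqref{coarse} and Lemma \ref{inter}.
In (2), $q(x)$ is uniformly close to $xP_{\{t\}}$ for every $t\in S$.
By Lemma \ref{inter}\,(a) with $J=S$, it is uniformly close to $x\langle\Delta\rangle$.
\end{proof}

Let $\FF_0[\Gamma]$ be the finite set of elements ${}^xs$, where $s$ and $t$ are adjacent vertices and $x$ is a word of length at most $3$ in $s^{\pm1},t^{\pm1}$.

\begin{prop}\label{expand}
A quasi-isometry $q$ of $G$ that fixes every element of $\FF_0[\Gamma]$ fixes every conjugate of every generator.
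\end{prop}

\begin{proof}
Let $\FF$ be the set of conjugates of generators fixed by $q$.
We argue by induction on $n$.

\emph{Case 1: $\Gamma$ is $A_3$ or $H_3$.}
Write $S=\{s,t,r\}$ with $m_{s,t}=m\in\{3,5\}$, $m_{t,r}=3$ and $m_{s,r}=2$.
Let $\XX$ be the set of $g\in A$ such that ${}^gs,{}^gt,{}^gr\in\FF$.
For $g\in\XX$, $i,j\in\Z$ and $\varepsilon=\pm1$ we have the following rules.
\begin{itemize}
\item[(R1)]
$gs^i\in\XX$ if ${}^{gs^i}t\in\FF$, and $gr^i\in\XX$ if ${}^{gr^i}t\in\FF$.
Also $gt^i\in\XX$ if one of ${}^{gt^i}s$, ${}^{gt^i}r$ lies in $\FF$.
\item[(R2)]
If $gs^i,gr^j\in\XX$, then $gs^ir^j\in\XX$.
\item[(R3)]
$gt^\varepsilon\in\XX$ if and only if $gr^{-\varepsilon}\in\XX$.
\item[(R4)]
If $gs^i,gt^\varepsilon\in\XX$, then $gs^it^\varepsilon\in\XX$.
\end{itemize}
Indeed, by Corollary \ref{rules}, $q$ fixes ${}^xz_{\{s,t\}}$ and ${}^xz_{\{t,r\}}$ for all $x\in\XX$.
The first part of (R1) is obvious.
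The second follows from Corollary \ref{rules}, because $t$ commutes with both twists.
For (R2), the conjugates of these twists by $gs^ir^j$ are ${}^{gr^j}z_{\{s,t\}}$ and ${}^{gs^i}z_{\{t,r\}}$, so Corollary \ref{rules} gives ${}^{gs^ir^j}t\in\FF$.
Rule (R3) follows from (R1) and ${}^{t^\varepsilon}r={}^{r^{-\varepsilon}}t$, and (R4) follows from (R2) and (R3).

Call $g$ \emph{good} if $g$, $gs^{\pm1}$ and $gt^{\pm1}$ lie in $\XX$.

\emph{Claim.}
If $g$ is good, then so is every element of $gA_{\{s,t\}}$.

\emph{Proof of the claim.}
We may take $g=1$.
Let $\nabla=\Delta_{\{s,t\}}$, and let $\YY$ be the set of $x\in A_{\{s,t\}}$ with ${}^xs,{}^xt\in\FF$.
Conjugation by $\nabla$ exchanges $s$ and $t$, so $\YY\nabla=\YY$.
By (R1), an element of $\YY$ which is adjacent in the Cayley graph of $A_{\{s,t\}}$ to an element of $\XX$ lies in $\XX$.

By (R4), $st$ and $s^{-1}t^{-1}$ lie in $\XX$.
It follows that $[1,\nabla]\subset\YY$.
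Indeed, for $m=5$ the conjugates involved are $s$, $t$ and
\[
{}^st,\quad{}^{st}s,\quad{}^{sts}t={}^{t^{-1}}s,\quad{}^ts,\quad{}^{ts}t={}^{s^{-1}t^{-1}}s,\quad{}^{tst}s={}^{s^{-1}}t,
\]
and for $m=3$ they are $s$, $t$, ${}^st$ and ${}^ts$.
So $[\nabla^{-1},1]\subset\YY$ as well, and both intervals lie in $\XX$.
The four neighbors of $\nabla^{\pm1}$ lie in $\YY$, because those of $1$ do.
Hence $\nabla$ and $\nabla^{-1}$ are good.

Let $y=s\nabla^{-1}s=t^{-1}s^{-1}\cdots t^{-1}$, an alternating word of length $m-2$.
The elements $y$, $ys^{-1}$ and $yt$ lie in $[\nabla^{-1},1]$.
By (R4), $ys^{-1}t=s^2\nabla^{-1}$ lies in $\XX$, hence $s^2\in\YY$ and $s^2\in\XX$.
Also $st^{\pm1}\in\XX$ by (R4), so $s$ is good.
The rules are unchanged when all generators are inverted, so $s^{-1}$ is good too.
Since $s$ and $\nabla$ generate $A_{\{s,t\}}$, the claim follows.

Call $g$ \emph{very good} if it is good and $g\langle r\rangle\subset\XX$.
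Suppose $g$ is very good.
By (R2) and (R3) each $gr^j$ is good, hence very good.
By the claim and (R2), $gs^\varepsilon$ is very good.
The element $gt^\varepsilon$ is good, and
\[
{}^{gt^\varepsilon r^j}t={}^{gr^{-\varepsilon}t^{j-\varepsilon}}r\in\FF
\]
by the claim applied to $gr^{-\varepsilon}$.
So $gt^\varepsilon$ is very good.
It therefore suffices to show that $1$ is very good, for then $\XX=A$.

By (R1) and the hypothesis, $1$ is good and $tr,trt^{\pm1}\in\XX$.
By the claim $ts^{\pm1}\in\XX$, so $trs^{\pm1}\in\XX$ by (R2).
Thus $tr$ is good, and the claim gives ${}^{r^{j-1}}t={}^{trt^j}r\in\FF$ for all $j$.
Hence $1$ is very good.

\emph{Case 2: $\Gamma=B_3$.}
Sending the generators to $s^2,t,r$ embeds $A[B_3]$ in $A[A_3]$ as the index $4$ subgroup of braids that fix the first endpoint, and center is sent onto center (see \cite{CC}).
So $q$ can be viewed as a quasi-isometry of $G[A_3]$.
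It fixes $s$, ${}^{t^{\pm1}}s={}^{s^{\mp1}}t$, and the elements of $\FF_0[A_3]$ associated with the edge $\{t,r\}$.
This is all that was used in Case 1.

\emph{Case 3: $n\ge4$.}
Let $s\in S$, $a=s^{\pm1}$, and let $\sigma\in\FF_0[\Gamma]$ be associated with an edge $\{t,t'\}$.
It suffices to show that $\tau={}^a\sigma$ lies in $\FF$.
Indeed, the hypothesis then passes from $q$ to $x\mapsto a^{-1}q(ax)$, and induction on word length shows that $q$ fixes all conjugates of $\FF_0[\Gamma]$.

We may assume that $s$ does not commute with both $t$ and $t'$.
Then $\{s,t,t'\}$ spans a proper subtree of $\Gamma$, so it misses a leaf $p$.
Set $J=S\setminus\{p\}$.
By Corollary \ref{rules}\,(1), $q$ fixes $z_J$.
Lemma \ref{plus} and the decomposition of steps in the proof of Lemma \ref{regions} show that $P_J=A_J\langle\Delta\rangle$.
So $A_J$ acts properly and cocompactly on the image of $P_J$ in $G$, which is coarsely geodesic, and the set of twist lines of $P_J$ is quasi-isometric to $G[\Gamma_J]=A_J/Z(A_J)$.
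By Proposition \ref{preserve}, $q$ induces a quasi-isometry of $G[\Gamma_J]$, and the latter fixes the elements of $\FF_0[\Gamma_J]$.
By the induction hypothesis and Corollary \ref{rules}\,(2), it is at bounded distance from the identity.
As $\tau\in A_J$, it follows that $q(\langle\tau\rangle)$ lies in a bounded neighborhood of $\langle\tau,z_J\rangle$.

If $\Gamma$ has a leaf $p'\notin\{p,t,t'\}$, set $I=S\setminus\{p'\}$.
Otherwise $\Gamma$ is a path with the edge $\{t,t'\}$ at one end and $p$ at the other, and we set $I=\{p\}$.
In both cases $I$ is special and $z_I$ commutes with $\sigma$.
No nontrivial power of $z_J$ commutes with $z_I$, by Cumplido--Gebhardt--Gonz\'alez-Meneses--Wiest \cite[Theorem 2.2 and Lemma 4.6]{CGGW}, because neither of $A_I$, $A_J$ contains the other and they do not commute.
Since ${}^aS\subset\FF_0[\Gamma]$, the map $q$ fixes ${}^az_I$, by Corollary \ref{rules}\,(1) if necessary.
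By Proposition \ref{preserve}, $q(\langle\tau\rangle)$ lies in a bounded neighborhood of $Z_A({}^az_I)$.
As $a$ commutes with $z_J$, this centralizer meets $\langle\tau,z_J\rangle$ in $\langle\tau\rangle$.
By \eqref{coarse}, $q$ fixes $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Choose $R$ so that Lemma \ref{start} applies to every element of the finite set $\FF_0[\Gamma]$.
Under either hypothesis, $q$ fixes these elements.
We conclude by Proposition \ref{expand} and Corollary \ref{rules}\,(2).
\end{proof}

\section{Groups quasi-isometric to $A/Z(A)$ and to $A$}\label{sec7}

\begin{lem}\label{action}
Let $\Lambda$ be a group and let $(q_h)_{h\in\Lambda}$ be $K$-quasi-isometries of $G$ whose classes define a homomorphism $\Lambda\to\QI(G)$.
Then there exist a finite index subgroup $\Lambda_0$, a homomorphism $\varphi:\Lambda_0\to G$ and a constant $D$ such that $d(q_h(x),\varphi(h)x)\le D$ for all $h\in\Lambda_0$ and $x\in G$.
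\end{lem}

\begin{proof}
Let $\Lambda_0$ be the preimage of $G\subset\QI(G)$ and let $\varphi:\Lambda_0\to G$ be the induced homomorphism.
The bound $D$ comes from Theorem \ref{local} applied to $\varphi(h)^{-1}q_h$.

The maps $p_h:x\mapsto q_h(1)^{-1}q_h(x)$ are $K$-quasi-isometries fixing $1$, so they have only finitely many restrictions to a given ball.
If $p_h$ and $p_{h'}$ agree on a ball whose radius is large enough in terms of $K$, then $p_h^{-1}p_{h'}$ is at bounded distance from the identity by Theorem \ref{local}.
In that case $h'h^{-1}\in\Lambda_0$.
So $\Lambda_0$ has finite index.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{action} to the maps $q_h:x\mapsto f(h\,f^{-1}(x))$.
For $h\in\Lambda_0$ the point $f(h)$ is uniformly close to $q_h(f(1))$, hence to $\varphi(h)$.
So $\varphi$ is a quasi-isometry, and therefore it has finite kernel and finite index image.
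\end{proof}

The last two theorems use a result on products, which we quote in the case we need.
Two points of a geodesic space lie in the same \emph{leaf} if they are joined by a path contained in every path joining them.
A space is of \emph{coarse type I} if every leaf of each of its asymptotic cones is a geodesically complete tree that branches everywhere.

\begin{thm}[{Kapovich--Kleiner--Leeb \cite[Theorem B]{KKL}}]\label{kkl}
Let $f$ be a $K$-quasi-isometry from $\Z^k\times M_1\times\dots\times M_p$ to $\Z^{k'}\times M'_1\times\dots\times M'_{p'}$, where the $M_i$ and $M'_i$ are of coarse type I.
Then $k=k'$ and $p=p'$.
After renumbering, $f$ induces quasi-isometries $M_i\to M'_i$, which commute with $f$ and the projections up to an error depending only on $K$ and on the spaces.
\end{thm}

This applies to $G[\Gamma]$ for every connected $\Gamma$ of spherical type and of rank at least $2$.
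Indeed, this group is acylindrically hyperbolic by Calvez--Wiest \cite{CW}, so it contains a Morse free subgroup of rank $2$ by \cite{DGO,Sis}.
In an asymptotic cone, the limit of this subgroup is a tree that branches everywhere, and it lies in a leaf (see \cite[Proposition 3.24]{DMS}).
The cone is homogeneous and leaves are complete trees, so every leaf is as required.

\begin{proof}[Proof of Theorem \ref{central}]
Let $f:\Lambda\to G\times\Z$ be a quasi-isometry and let $\bar f$ be its first component.
By Theorem \ref{kkl} the maps $x\mapsto f(h\,f^{-1}(x))$, $h\in\Lambda$, induce quasi-isometries of $G$ with uniform constants.
Lemma \ref{action} gives $\varphi:\Lambda_0\to G$ at bounded distance from $\bar f$.
Its image is coarsely dense, hence of finite index.
Its kernel is at finite Hausdorff distance from the quasi-geodesic $f^{-1}(\{1\}\times\Z)$, hence it is finitely generated and two-ended.
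\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Commensurable groups are quasi-isometric.
For the converse, an Artin group of spherical type is commensurable with $\Z^k\times G_1\times\dots\times G_p$, where $k$ is the number of components of its graph and the $G_i$ are the central quotients of the components of rank at least $2$.
By Theorem \ref{kkl} it suffices to show that two quasi-isometric groups $G_i$ and $G'_i$ of this form are commensurable.
If both come from graphs of rank $2$, then both contain a nonabelian free group of finite index.
Otherwise, say the graph of $G'_i$ has rank at least $3$.
Theorem \ref{main} gives a homomorphism from a finite index subgroup of $G_i$ onto a finite index subgroup of $G'_i$ with finite kernel, and this kernel is trivial by \eqref{icc}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AL} J. Aramayona, C. Leininger, \emph{Exhausting curve complexes by finite rigid sets}, Pacific J. Math. 282 (2016).
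\bibitem{BKMM} J. Behrstock, B. Kleiner, Y. Minsky, L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).
\bibitem{Bes} M. Bestvina, \emph{Non-positively curved aspects of Artin groups of finite type}, Geom. Topol. 3 (1999).
\bibitem{BKS1} M. Bestvina, B. Kleiner, M. Sageev, \emph{The asymptotic geometry of right-angled Artin groups, I}, Geom. Topol. 12 (2008).
\bibitem{BKS2} M. Bestvina, B. Kleiner, M. Sageev, \emph{Quasiflats in CAT(0) 2-complexes}, Algebr. Geom. Topol. 16 (2016).
\bibitem{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie, Chapitres IV--VI}, Hermann, 1968.
\bibitem{Bow} B. Bowditch, \emph{Large-scale rigidity properties of the mapping class groups}, Pacific J. Math. 293 (2018).
\bibitem{BS} E. Brieskorn, K. Saito, \emph{Artin-Gruppen und Coxeter-Gruppen}, Invent. Math. 17 (1972).
\bibitem{CW} M. Calvez, B. Wiest, \emph{Acylindrical hyperbolicity and Artin--Tits groups of spherical type}, Geom. Dedicata 191 (2017).
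\bibitem{CP} F. Castel, L. Paris, \emph{Endomorphisms of Artin groups of type D}, arXiv:2307.02880.
\bibitem{Cha} R. Charney, \emph{Artin groups of finite type are biautomatic}, Math. Ann. 292 (1992).
\bibitem{CC} R. Charney, J. Crisp, \emph{Automorphism groups of some affine and finite type Artin groups}, Math. Res. Lett. 12 (2005).
\bibitem{Cum} M. Cumplido, \emph{On the minimal positive standardizer of a parabolic subgroup of an Artin--Tits group}, J. Algebraic Combin. 49 (2019).
\bibitem{CGGW} M. Cumplido, V. Gebhardt, J. Gonz\'alez-Meneses, B. Wiest, \emph{On parabolic subgroups of Artin--Tits groups of spherical type}, Adv. Math. 352 (2019).
\bibitem{CuP} M. Cumplido, L. Paris, \emph{Commensurability in Artin groups of spherical type}, Rev. Mat. Iberoam. 38 (2022).
\bibitem{DGO} F. Dahmani, V. Guirardel, D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
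\bibitem{Del} P. Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. 17 (1972).
\bibitem{DMS} C. Dru\c tu, S. Mozes, M. Sapir, \emph{Divergence in lattices in semisimple Lie groups and graphs of groups}, Trans. Amer. Math. Soc. 362 (2010).
\bibitem{DG} J. Dyer, E. Grossman, \emph{The automorphism groups of the braid groups}, Amer. J. Math. 103 (1981).
\bibitem{God} E. Godelle, \emph{Normalisateur et groupe d'Artin de type sph\'erique}, J. Algebra 269 (2003).
\bibitem{Hae} T. Haettel, \emph{Lattices, injective metrics and the $K(\pi,1)$ conjecture}, Algebr. Geom. Topol. 24 (2024).
\bibitem{Ham} U. Hamenst\"adt, \emph{Geometry of the mapping class groups III: Quasi-isometric rigidity}, arXiv:math/0512429.
\bibitem{Her} J. Hern\'andez Hern\'andez, \emph{Exhaustion of the curve graph via rigid expansions}, Glasg. Math. J. 61 (2019).
\bibitem{Hua} J. Huang, \emph{Quasi-isometric classification of right-angled Artin groups I: the finite out case}, Geom. Topol. 21 (2017).
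\bibitem{HO} J. Huang, D. Osajda, \emph{Quasi-Euclidean tilings over 2-dimensional Artin groups and their applications}, preprint, 2017.
\bibitem{HOV} J. Huang, D. Osajda, N. Vaskou, \emph{Rigidity and classification results for large-type Artin groups}, preprint, 2024.
\bibitem{KKL} M. Kapovich, B. Kleiner, B. Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology 37 (1998).
\bibitem{Par} L. Paris, \emph{Parabolic subgroups of Artin groups}, J. Algebra 196 (1997).
\bibitem{PS1} L. Paris, I. Soroko, \emph{Endomorphisms of Artin groups of type $B_n$}, arXiv:2409.12552.
\bibitem{PS2} L. Paris, I. Soroko, \emph{Automorphisms of the Artin group of type $D_5$}, arXiv:2606.26082.
\bibitem{Sal} M. Salvetti, \emph{The homotopy type of Artin groups}, Math. Res. Lett. 1 (1994).
\bibitem{Sis} A. Sisto, \emph{Quasi-convexity of hyperbolically embedded subgroups}, Math. Z. 283 (2016).
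\bibitem{Sor} I. Soroko, \emph{Artin groups of types $F_4$ and $H_4$ are not commensurable with that of type $D_4$}, Topology Appl. 300 (2021).
\bibitem{Waj} B. Wajnryb, \emph{Artin groups and geometric monodromy}, Invent. Math. 138 (1999).
\end{thebibliography}

\end{document}
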